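\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\mr}{mr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}
\newcommand{\F}{{\mathbf F}}
\newcommand{\Ff}{{\mathcal F}}
\newcommand{\Hh}{{\mathcal H}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Large girth and small $p$-rank]{Opposite chambers in twin trees
and matrices of small $p$-rank with no short cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the subgraphs which must occur in the support of an $n\times n$
matrix with nonzero diagonal and rank $o(n)$. Over a field of positive
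characteristic we show that these are exactly the forests. For every prime $p$
and every $g\geq 3$ we construct infinitely many graphs of girth greater than
$g$ whose adjacency matrices satisfy $\rank_p(I+A)\leq 2n^{1-\eps}$, where
$\eps=1/(400g^4\log p)$. Earlier constructions exclude only odd cycles, or only
cycles of bounded length. It follows that graphs of arbitrarily large girth
carry storage codes of rate tending to $1$ and index codes of sublinear length.
\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be a field and let $\Gamma$ be a graph or digraph on $n$ vertices,
without loops. A matrix $M$ over $k$, with rows and columns indexed by the
vertices, is said to {\it fit} $\Gamma$ if its diagonal entries are nonzero and
$M_{vw}=0$ whenever $v\neq w$ and there is no edge from $v$ to $w$. The least
rank of such a matrix is the {\it minrank} $\mr_k\Gamma$, introduced by Haemers
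\cite{Haemers}. The most obvious matrix fitting $\Gamma$ is $I+A$, where $A$ is
the adjacency matrix.

An independent set indexes a nonsingular diagonal submatrix, so its size is a
lower bound for $\mr_k\Gamma$. A partition of the vertices into $c$ cliques
gives a fitting matrix of rank $c$. If $\Gamma$ has no triangles then
$c\geq n/2$, and a smaller rank needs some other explanation. This leads to the
following problem. Which subgraphs must $\Gamma$ contain if
$\mr_k\Gamma=o(n)$? In particular, must it contain a cycle of bounded length?

The study of this problem goes back to Codenotti, Pudl\'ak and Resta \cite{CPR}
and Pudl\'ak \cite{Pudlak}, whose motivation was matrix rigidity. It also
arises in information theory. The minrank is the optimal length of a linear
index code \cite{BBJK}. The kernel of a fitting matrix is a {\it storage code}
on $\Gamma$, that is, a set of words in which the symbol at each vertex is
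determined by the symbols at its neighbours. Storage codes are in turn
equivalent to strategies for the guessing game on $\Gamma$ (see \cite{CDR}).

Odd cycles are known to be avoidable. Matrices of rank $O(n^{2/3})$ with no
transitive triangle were found in \cite{CPR}. Golovnev and Haviv \cite{GH}
constructed, for each $g$, graphs with no odd cycle of length at most $g$ and
with minrank at most $n^{1-\delta}$ over every finite field, where
$\delta=\delta(g)>0$. Barg and Z\'emor \cite{BZ} obtained storage codes of rate
tending to $3/4$ on triangle-free Cayley graphs of elementary abelian
$2$-groups, and this limit was raised to $1$ in \cite{BSY} and \cite{HX}.
Most recently, Lu, Wu and Zhou \cite{LWZ} have given triangle-free graphs for
which $I+A$ has rank $O(n^{3/4})$ over every field.

For even cycles the characteristic of $k$ matters. Suppose that $\Gamma$ is a
regular graph of degree $q-1$ and girth at least $5$, and put $M=I+A$. Then
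$\tr M^2=nq$ and $\tr M^4=n(2q^2+q-2)$, so in characteristic zero the
Cauchy--Schwarz inequality gives
\begin{equation}\label{charzero}
\rank M\geq (\tr M^2)^2/\tr M^4\geq n/3.
\end{equation}
Bounds of this kind for more general real and complex matrices can be found in
\cite{Pudlak} and \cite{BDWY}. In characteristic $p$, on the other hand, the
incidence matrices of projective planes show that a matrix of small rank need
not contain a $2\times 2$ submatrix with all entries nonzero. One can go a
little further with other generalized polygons, but by the theorem of Feit and
Higman \cite{FH} the thick finite ones have bounded girth. As far as we know,
it has been open for every field of positive characteristic whether minrank
$o(n)$ is compatible with arbitrarily large girth. In this paper we show that
it is, and so determine the unavoidable subgraphs over all such fields.

\section{Opposite chambers in a twin tree}\label{graphs}

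Throughout, $p$ is a prime, $q=p^t$, and logarithms are natural. The kind of
saving we seek appears in a theorem of Sin \cite{Sin}. In the building of a Chevalley group over
$\F_q$, an oppositeness relation defines a map of permutation modules in
characteristic $p$ whose image is a simple module $L((q-1)\omega)$. By
Steinberg's theorem this module is the tensor product of $t$ Frobenius twists
of $L((p-1)\omega)$. Thus a saving in rank at the prime field is repeated once
for each of the $t$ digits of $q-1$.

\begin{example}
A point and a line of the projective plane over $\F_q$ are opposite if they are
not incident. The oppositeness matrix has $p$-rank $\binom{p+1}{2}^t$, and the
$p$-rank of the incidence matrix is greater by one. We may order the lines so
that the incidence matrix has ones on the diagonal. It then has size
$n=q^2+q+1$, and for $p=2$ its rank is about $n^{0.793}$.
\end{example}

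To remove the bound on the girth, we replace the plane by a tree. Let $T$ be an
indeterminate, and for $a\in\F_q$ set
$$
x(a)=\begin{pmatrix}1&aT\\0&1\end{pmatrix},\qquad
y(a)=\begin{pmatrix}1&0\\aT&1\end{pmatrix}.
$$
After conjugation by $\mathrm{diag}(1,T)$ these matrices form the two simple
root groups of $\SL_2(\F_q[T^2,T^{-2}])$. The latter group acts on a twin tree
\cite{RT}, and the two root groups generate a subgroup acting regularly on a
connected component of the set of chambers opposite a fixed chamber. This
interpretation explains the construction, but the proofs use only the matrices.
Define
\begin{equation}
u(a)=x(a)y(a),\qquad s(a)=x(a)y(a)x(a).
\end{equation}
Then $u(0)=s(0)=I$ and $s(-a)=s(a)^{-1}$. Each of $u(a)$ and $s(a)$ has lower
left entry $aT$, and so determines $a$.

Fix an integer $g\geq3$ and put $r=2g+1$. Let $G$ be the group of all matrices
\begin{equation}\label{coords}
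X=I+X_1T+\cdots+X_rT^r,\qquad X_j\in\mathrm{Mat}_2(\F_q),
\end{equation}
under multiplication modulo $T^{r+1}$. Its order is $n=q^{4r}$.
Let $\Gamma(g,q)$ be the graph with vertex set $G$ in which $X$ is joined to
$Xs(a)$ for each $a\neq0$. It is regular of degree $q-1$. Let $\vec\Gamma(g,q)$
be the digraph with vertex set $G$ and an edge from $X$ to $Xu(a)$ for each
$a\neq0$. By a {\it cycle} of a digraph we mean a cycle of the underlying
multigraph, with its edges directed in any way. In particular, two opposite
edges form a cycle of length $2$.

We shall show that these graphs have no cycle of length at most $g$, and that
the ratio of $\rank_p(I+A)$ to $n$ decays exponentially with $t$. The image of
$I+A$ is not in general a simple module. What our setting shares with \cite{Sin} is the
independence of the digits. The permutation module has a filtration whose
associated graded space is a tensor product of $t$ copies of the one for the
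prime field, and $I+A$ lowers this filtration by $p-1$ for each factor. After
proving the rank bound we classify the unavoidable subgraphs and give some
applications.

\section{Some lemmas on words and digit sums}

\begin{lemma}\label{alt}
Let $1\leq m\leq r$. A product of $m$ factors, alternately of the forms $x(c)$
and $y(c)$ and with all parameters nonzero, is not the identity of $G$.
\end{lemma}
\begin{proof}
The $i$th factor is $I+c_iTE_i$, where the $E_i$ are alternately the matrix
units $E_{12}$ and $E_{21}$. The coefficient of $T^m$ in the product is
$c_1\cdots c_mE_1\cdots E_m$, a nonzero multiple of a matrix unit.
\end{proof}

\begin{lemma}\label{girth}
Neither $\Gamma(g,q)$ nor $\vec\Gamma(g,q)$ has a cycle of length at most $g$.
\end{lemma}
\begin{proof}
A cycle of length $\ell\leq g$ in $\Gamma(g,q)$ gives a relation
$s(a_1)\cdots s(a_\ell)=I$ in which $a_i\neq0$ for all $i$ and
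$a_i+a_{i+1}\neq0$ for $i<\ell$. Its left side equals
$$
x(a_1)\,y(a_1)\,x(a_1+a_2)\,y(a_2)\cdots
x(a_{\ell-1}+a_\ell)\,y(a_\ell)\,x(a_\ell).
$$
This has $2\ell+1\leq r$ factors, contrary to Lemma~\ref{alt}.

A cycle of length $\ell\leq g$ in $\vec\Gamma(g,q)$ gives a relation
$u(a_1)^{\pm1}\cdots u(a_\ell)^{\pm1}=I$ in which all $a_i$ are nonzero, and
$a_i\neq a_{i+1}$ whenever the corresponding exponents differ. Write each term
as $x(a_i)y(a_i)$ or $y(-a_i)x(-a_i)$. Two consecutive factors have the same
form only where terms with different exponents meet, and there they combine
into one factor with parameter $\pm(a_i-a_{i+1})\neq0$. No factor takes part in
two such combinations. We obtain an alternating product with at least $\ell+1$
and at most $2\ell$ factors, again contrary to Lemma~\ref{alt}.
\end{proof}

Next, let $\Ff$ be the algebra of functions from $\F_q^m$ to $\F_q$, with
coordinates $z_1,\ldots,z_m$. A monomial $z_1^{e_1}\cdots z_m^{e_m}$ is
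{\it reduced} if $e_i\leq q-1$ for all $i$. The reduced monomials form a basis
of $\Ff$. Give each coordinate $z_i$ a positive integer weight $w_i$, and define
the {\it weight} of any monomial, reduced or not, to be
$$
w_1\sigma(e_1)+\cdots+w_m\sigma(e_m),
$$
where $\sigma(e)$ is the sum of the digits of $e$ in base $p$. For real $d$, let
$\Ff_d$ be the span of the reduced monomials of weight at most $d$.

\begin{lemma}\label{filt}
Every monomial of weight at most $d$ lies in $\Ff_d$. If $f\in\Ff_d$ and
$f'\in\Ff_{d'}$, then $ff'\in\Ff_{d+d'}$ and $f^p\in\Ff_d$.
\end{lemma}
\begin{proof}
We have $\sigma(e+e')\leq\sigma(e)+\sigma(e')$ and $\sigma(pe)=\sigma(e)$.
Suppose that $e=bq+c$ with $b\geq1$ and $0\leq c<q$. Then $z^e=z^{b+c}$ as
functions on $\F_q$, while $b+c<e$ and
$\sigma(b+c)\leq\sigma(b)+\sigma(c)=\sigma(e)$. By repeating this step we can
reduce any monomial without increasing its weight. This proves the first
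assertion. The others follow by expanding $ff'$ and $f^p$ term by term, since
the $p$th power map is additive.
\end{proof}

The generating function of the reduced monomials by weight is
\begin{equation}\label{series}
\Bigl(\prod_{i=1}^m\bigl(1+\xi^{w_i}+\cdots+\xi^{(p-1)w_i}\bigr)\Bigr)^t,
\end{equation}
the $t$th power of the one for the prime field. This identity plays the part of
the tensor product theorem. Put
$$
\Delta=t(p-1),\qquad \mu=\frac{\Delta}{2}\sum_{i=1}^m w_i,\qquad
S=\sum_{i=1}^m w_i^2.
$$

\begin{lemma}\label{tail}
At most $2q^me^{-t/(2S)}$ reduced monomials have weight differing from $\mu$ by
$\Delta/2$ or more.
\end{lemma}
\begin{proof}
Choose a reduced monomial uniformly at random. The $mt$ digits of its exponents
are independent and uniform on $\{0,\ldots,p-1\}$. Its weight $W$ therefore has
mean $\mu$ and is a sum of independent terms, of which $t$ take values in
$[0,(p-1)w_i]$ for each $i$. Hoeffding's inequality \cite[Theorem 2]{Hoeffding}
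states that a sum of independent variables, with values in intervals of lengths
$L_j$, differs from its mean by $\lambda>0$ or more with probability at most
$2\exp(-2\lambda^2/\sum_j L_j^2)$. Here $\lambda=t(p-1)/2$ and
$\sum_j L_j^2=t(p-1)^2S$.
\end{proof}

\section{Filtered permutation modules and their incidence maps}

Let $A$ be the adjacency matrix of $\Gamma(g,q)$. Since $s(0)=I$ and the
elements $s(a)$ are distinct, $I+A$ acts on functions on $G$ by the rule
\begin{equation}\label{action}
((I+A)f)(X)=\sum_{a\in\F_q}f(Xs(a)).
\end{equation}
The same holds for $\vec\Gamma(g,q)$, with $u(a)$ in place of $s(a)$. Our main
result is the following.

\begin{theorem}\label{main}
Let $g\geq3$, $q=p^t$ and $n=q^{8g+4}$. Each of $\Gamma(g,q)$ and
$\vec\Gamma(g,q)$ has $n$ vertices and no cycle of length at most $g$, and its
adjacency matrix $A$ satisfies
$$
\rank_p(I+A)\leq 2n\,e^{-t/(42g^3)}\leq 2n^{1-\eps},
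\qquad\text{where }\eps=\frac{1}{400g^4\log p}.
$$
\end{theorem}

We first bound the rank of a general operator of the shape (\ref{action}), and
then specialize to $G$.

\subsection*{Summation over a parameter}

We keep the notation $\Ff$, $w_i$, $\Delta$, $\mu$ and $S$ of the previous
section. Let $\Ff'$ be the algebra of functions on $\F_q^m\times\F_q$, filtered
in the same way, with the extra coordinate $a$ given weight $1$.

\begin{theorem}\label{general}
Let $\phi=(\phi_1,\ldots,\phi_m):\F_q^m\times\F_q\to\F_q^m$ be a map such that
$\phi_i\in\Ff'_{w_i}$ for all $i$. Define $\eta:\Ff\to\Ff$ by
$$
\eta(f)(z)=\sum_{a\in\F_q}f(\phi(z,a)).
$$
Then $\eta(\Ff_d)\subseteq\Ff_{d-\Delta}$ for all $d$, and
$\rank\eta\leq 2q^me^{-t/(2S)}$.
\end{theorem}
\begin{proof}
Let $f=z_1^{e_1}\cdots z_m^{e_m}$ be a reduced monomial of weight at most $d$,
and write $e_i=\sum_{h=0}^{t-1}e_{ih}p^h$ in base $p$. By Lemma~\ref{filt},
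each $\phi_i^{p^h}$ lies in $\Ff'_{w_i}$, and so
$$
f\circ\phi=\prod_{h=0}^{t-1}\prod_{i=1}^m\bigl(\phi_i^{p^h}\bigr)^{e_{ih}}
\in\Ff'_d.
$$
Hence we can write
$$
f(\phi(z,a))=\sum_{e=0}^{q-1}f_e(z)a^e,\qquad f_e\in\Ff_{d-\sigma(e)}.
$$
The sum of $a^e$ over $\F_q$ is zero for $0\leq e<q-1$ and is $-1$ for $e=q-1$.
Thus $\eta(f)=-f_{q-1}$. As $\sigma(q-1)=\Delta$, the first assertion follows.

Now take $d=\mu+\Delta/2$. Then
$$
\rank\eta\leq\dim\eta(\Ff_d)+\dim(\Ff/\Ff_d)
\leq\dim\Ff_{\mu-\Delta/2}+\dim(\Ff/\Ff_{\mu+\Delta/2}).
$$
The right side counts the reduced monomials whose weight is at most
$\mu-\Delta/2$ or greater than $\mu+\Delta/2$, so Lemma~\ref{tail} applies.
\end{proof}

\begin{remark}
The device of splitting a filtration near its middle and estimating the two
tails is that of Croot, Lev and Pach \cite{CLP}. Green \cite{Green} combined it
with digit sums and summation along a polynomial map in an abelian group, and
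his argument is the closest to Theorem~\ref{general} that we know. Versions for
nonabelian $p$-groups were given in \cite{Petrov} and \cite{BCCGU}. The new
point here is that the method applies to relations of arbitrarily large girth.
\end{remark}

\subsection*{Proof of Theorem~\ref{main}}
The assertion about cycles is Lemma~\ref{girth}. By (\ref{coords}) we may
identify $G$ with $\F_q^{4r}$. Give weight $j$ to each of the four entries of
$X_j$, and put $X_0=I$. The entries of $s(a)$ are polynomials in the product
$aT$ with coefficients in $\F_p$, so $s(a)=\sum_{i\geq0}C_ia^iT^i$ for certain
constant matrices $C_i$. The coefficient of $T^j$ in $Xs(a)$ is
$$
\sum_{i=0}^jX_{j-i}C_ia^i.
$$
Every monomial in an entry of the $i$th term has weight
$(j-i)+\sigma(i)\leq j$. By Lemma~\ref{filt}, the map $\phi(X,a)=Xs(a)$
therefore satisfies the hypothesis of Theorem~\ref{general}. By (\ref{action}),
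the matrix of the corresponding operator $\eta$ is $I+A$. The same reasoning
applies to $u(a)$.

It remains to estimate the constants. Since $g\geq3$, we have $r\leq7g/3$,
$r+1\leq8g/3$ and $2r+1\leq5g$. Hence
\begin{equation}\label{Sbound}
S=4\sum_{j=1}^rj^2=\frac23\,r(r+1)(2r+1)\leq21g^3,
\end{equation}
and Theorem~\ref{general} gives the first inequality. Also
$\log n=4rt\log p\leq\frac{28}{3}gt\log p$, so
$$
\frac{t}{42g^3}\geq\frac{\log n}{392g^4\log p}\geq\eps\log n,
$$
which gives the second.
\qed

\begin{remark}
The graphs are not connected, but their components are isomorphic to one
another. A component with $n_0\leq n$ vertices therefore has the same ratio of
rank to size, and satisfies $\rank_p(I+A)\leq2n_0^{1-\eps}$.
\end{remark}

\section{Unavoidable subgraphs}

We first pass to an arbitrary number of vertices, and compare the result with
the bound which comes from independent sets.

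\begin{proposition}\label{alln}
Let $k$ have characteristic $p$, let $g\geq3$, and let $m_k(n,g)$ be the least
value of $\mr_k\Gamma$ over all graphs $\Gamma$ on $n$ vertices with girth
greater than $g$. Then for all sufficiently large $n$,
$$
\tfrac13\,n^{1-1/\lfloor g/2\rfloor}\leq m_k(n,g)\leq n^{1-1/(1000g^4\log p)}.
$$
The upper bound is achieved by a matrix of the form $I+A$.
\end{proposition}
\begin{proof}
Let $t$ be the largest integer for which $N=p^{4rt}\leq\sqrt n$. For large $n$
we have $t\geq1$, and $N>p^{-4r}\sqrt n$. Take $\lfloor n/N\rfloor$ disjoint
copies of $\Gamma(g,p^t)$ and fewer than $N$ isolated vertices, making $n$
vertices in all. By Theorem~\ref{main},
$$
\rank_p(I+A)\leq2nN^{-\eps}+\sqrt n=O(n^{1-\eps/2}).
$$
As $\eps/2=1/(800g^4\log p)$, the upper bound follows.

For the lower bound, put $j=\lfloor g/2\rfloor$. If a subgraph of $\Gamma$ has
minimum degree $\delta\geq2$, then at least $(\delta-1)^j$ paths of length $j$
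start from any one of its vertices. Their endpoints are distinct, because the
girth exceeds $2j$. So every subgraph has a vertex of degree at most
$n^{1/j}+1$. Hence $\Gamma$ can be properly coloured with at most
$n^{1/j}+2\leq3n^{1/j}$ colours, and the largest colour class is an independent
set of the required size.
\end{proof}

Let $\Hh$ be a finite set of graphs. We call $\Hh$ {\it unavoidable over $k$} if
there is a constant $c>0$ such that every graph $\Gamma$ on $n$ vertices with
$\mr_k\Gamma<cn$ has a subgraph isomorphic to a member of $\Hh$. We make the
same definition for digraphs. The next theorem answers the question in the
Introduction.

\begin{theorem}\label{classification}
Let $k$ be a field of positive characteristic. A finite set of graphs is
unavoidable over $k$ if and only if it contains a forest. A finite set of
digraphs is unavoidable over $k$ if and only if it contains an orientation of a
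forest.
\end{theorem}
\begin{proof}
Let $p$ be the characteristic. Suppose that every member of $\Hh$ has a cycle,
and choose $g\geq3$ no smaller than the number of vertices of any member. By
Theorem~\ref{main}, the graphs $\Gamma(g,p^t)$, or the digraphs
$\vec\Gamma(g,p^t)$, contain no member of $\Hh$, while the ratio of their
minrank to their size tends to zero as $t\to\infty$. So $\Hh$ is not
unavoidable.

The converse is standard. A forest on $f$ vertices is a subgraph of a tree on
$f$ vertices. A theorem of Burr \cite{Burr} shows that a digraph whose
underlying graph has chromatic number at least $f^2$ contains every orientation
of every tree on $f$ vertices. The undirected analogue follows at once. Thus a
graph or digraph which omits a given forest on $f$ vertices has an independent
set of size at least $n/f^2$, and its minrank is at least $n/f^2$.
\end{proof}

\begin{remark}
Two quantitative questions are not settled here. The first is the exponent in
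Proposition~\ref{alln}. For fixed $p$, its distance from $1$ lies between
constant multiples of $g^{-4}$ and $g^{-1}$.

The second concerns the degree. To obtain rank at most $\delta n$ from
Theorem~\ref{main} we take $t\geq42g^3\log(2/\delta)$, so the degree grows with
the girth. We do not know whether $I+A$ can have nullity proportional to $n$,
modulo $p$, for regular graphs of fixed degree at least $3$ and girth tending to
infinity. Our graphs do give nullity at least $n/(13g^{3/2})$ for every $q$.
Indeed, by Theorem~\ref{general} the nullity is at least
$\dim\Ff_d-\dim\Ff_{d-\Delta}$ for each $d$. The weight of a random reduced
monomial has variance at most $t(p-1)^2S/4$. By Chebyshev's inequality, three
quarters of the reduced monomials have weights in an open interval of length
$2(p-1)\sqrt{tS}$. This interval is covered by at most $1+2\sqrt{S/t}$ intervals
of the form $(d-\Delta,d]$, and the claim follows from (\ref{Sbound}). For
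instance, the cubic graphs $\Gamma(g,4)$ have girth $\Omega(\log n)$, and $I+A$
has nullity $\Omega(n/(\log n)^{3/2})$ modulo $2$.
\end{remark}

\section{Examples}
In the first two examples $\Gamma$ is one of the graphs constructed in
Proposition~\ref{alln}, and $\rho=\rank_p(I+A)$.

\begin{example}
The kernel of $I+A$ over $\F_p$ is a linear storage code on $\Gamma$, in which
each symbol is minus the sum of its neighbours. Its rate $1-\rho/n$ tends to
$1$. This extends the existence of codes of rate tending to $1$, known from
\cite{GH}, \cite{BSY} and \cite{HX} when short odd cycles are forbidden, to
graphs of any fixed girth. Dually, the values of $\rho$ linear forms spanning
the row space of $I+A$ form an index code. From these values and the symbols of
its neighbours, every vertex can compute its own symbol.

The alphabet need not be a field. Take $p=2$, and embed an alphabet of any size
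$b\geq2$ in a field of characteristic $2$ and order at most $b^2$. Then $I+A$
takes at most $b^{2\rho}$ values on the $b^n$ words, and each fibre is a storage
code. So there is a storage code with at least $b^{n-2\rho}$ words. In the
language of \cite{CDR}, the guessing number of $\Gamma$ is $n-o(n)$, uniformly
in the size of the alphabet.
\end{example}

\begin{example}
The matrix $I+A$ is the Gram matrix of $n$ vectors in a nondegenerate symmetric
bilinear space of dimension $\rho$ over $\F_p$. This space is not alternating,
so it embeds in $\F_p^{\rho+1}$ with the standard inner product. Any $g$
vertices of $\Gamma$ induce a forest, which is bipartite. Hence, for some
$\delta=\delta(p,g)>0$ and arbitrarily large $d$, there is a family of at least
$d^{1+\delta}$ vectors in $\F_p^d$, any $g$ of which can be split into two
orthonormal sets. Their graph of nonorthogonal pairs has no short cycle of
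either parity. By (\ref{charzero}), the corresponding matrices $I+A$ for
$\Gamma(g,q)$, with $g\geq4$, have real rank at least $n/3$.
\end{example}

\begin{example}
Theorem~\ref{general} also applies to the bipartite graphs $D(m,q)$ of Lazebnik
and Ustimenko \cite{LU}, whose girth is at least $m+5$ for odd $m\geq3$. Their
points $v$ and lines $z$ both range over $\F_q^m$. Incidence is defined by one
equation for each $i=2,\ldots,m$, of the form
$$
v_i\pm z_i=\pm v_jz_{j'},\qquad j+j'\leq i.
$$
Give $z_i$ weight $i$, and let $\phi(z,a)$ be the unique point on the line $z$
with $v_1=a$. By induction on $i$ and Lemma~\ref{filt}, we have
$\phi_i\in\Ff'_i$. Since $S\leq m^3$, the incidence matrix has $p$-rank at most
$$
2q^me^{-t/(2m^3)}.
$$
Kim, Peled, Perepelitsa, Pless and Friedland \cite{KPPPF} used these matrices as
parity check matrices for binary codes. For $m=2$ and $m=3$ the dimensions are
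studied in \cite{KPPPF} and \cite{SX}. Our bound shows that, for every fixed
$m$, the rate of these codes tends to $1$ as $q$ runs through the powers of $2$.
\end{example}

\end{document}
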